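\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\St}{\operatorname{St}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title[Bi-Lipschitz Approximation of Quasi-Isometries]{Bi-Lipschitz Approximation of Quasi-Isometries of Uniformly Contractible Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Tukia and V\"ais\"al\"a, each quasi-isometry of real hyperbolic space lies at bounded distance from a bi-Lipschitz homeomorphism. We prove that in dimensions five and above the same holds for all uniformly contractible manifolds of bounded geometry and finite asymptotic dimension. The homeomorphism can even be made simplicial after bounded subdivisions.

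No curvature sign, boundary or group action is assumed. The theorem covers all uniformly contractible Gromov hyperbolic manifolds of bounded geometry, all simply connected solvable Lie groups, and the universal covers of many closed aspherical manifolds. In dimension four the statement is false, already for Gromov hyperbolic manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Quasi-isometries compare metric spaces at large scales and ignore everything else. A map $f:X\to Y$ is a \textit{quasi-isometry} if there are $L\ge1$ and $C\ge0$ such that
\[
L^{-1}d(x,x')-C\le d(fx,fx')\le L\,d(x,x')+C
\]
for all $x,x'\in X$, and each point of $Y$ is within $C$ of $f(X)$. Such a map need not be continuous. When $C=0$ it is a bi-Lipschitz homeomorphism, and it compares the two spaces at every scale.

One would like to know when $C$ can be removed by moving $f$ a bounded distance. For discrete spaces this is a counting problem, which Whyte \cite{Wh} showed can always be solved in the non-amenable case. For manifolds it is also a problem in topology. The model result is the following.

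\begin{thm}[Tukia--V\"ais\"al\"a \cite{TV2}]\label{thm:tv}
Each quasi-isometry of $\Hyp^n_\R$ is at bounded distance from a bi-Lipschitz homeomorphism.
\end{thm}

Xie \cite{Xi} extended Theorem \ref{thm:tv} to universal covers of closed negatively curved manifolds. Lukyanenko \cite{Lu} extended it to metric similarity spaces, a class that includes many homogeneous manifolds of negative curvature, for quasi-isometries fixing a distinguished boundary point. Both results exclude dimension four. The problem is posed in \cite{Lu} for an arbitrary Gromov hyperbolic manifold.

Some hypotheses are needed, since a quasi-isometry cannot detect small handles. We assume that the manifolds have \textit{bounded geometry} and are \textit{uniformly contractible}. Both conditions hold for every contractible Riemannian manifold with a co-compact isometry group. We replace hyperbolicity by the much weaker condition of \textit{finite asymptotic dimension}. Definitions are given in Section \ref{sec:defs}.

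\begin{thm}\label{thm:main}
Let $X$ and $Y$ be uniformly contractible manifolds of bounded geometry and dimension $n\ge5$. Suppose $X$ has finite asymptotic dimension. Then every quasi-isometry $X\to Y$ is at bounded distance from a bi-Lipschitz homeomorphism.
\end{thm}

We actually prove a combinatorial statement (Theorem \ref{thm:mainmain}): the homeomorphism is a simplicial isomorphism between bounded subdivisions of given triangulations. For hyperbolic manifolds the hypothesis on asymptotic dimension is automatic.

\begin{cor}\label{cor:hyp}
Let $X$ and $Y$ be uniformly contractible Gromov hyperbolic manifolds of bounded geometry and dimension $n\ge5$. Every quasi-isometry $X\to Y$ is at bounded distance from a bi-Lipschitz homeomorphism. If $X$ and $Y$ are visual, then every quasi-symmetry $\partial_\infty X\to\partial_\infty Y$ extends to a bi-Lipschitz homeomorphism $X\to Y$.
\end{cor}

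For universal covers we obtain a smooth map.

\begin{thm}\label{thm:covers}
Let $M$ and $M'$ be closed aspherical Riemannian manifolds of dimension $n\ge5$, and suppose $\pi_1M$ has finite asymptotic dimension. Then every quasi-isometry $\widetilde M\to\widetilde M'$ is at bounded distance from a bi-Lipschitz diffeomorphism. In particular, $\pi_1M$ and $\pi_1M'$ are quasi-isometric if and only if $\widetilde M$ and $\widetilde M'$ are bi-Lipschitz diffeomorphic.
\end{thm}

\begin{remark}
Theorem \ref{thm:main} also applies to all contractible homogeneous Riemannian manifolds of dimension at least five. Thus, in these dimensions, quasi-isometric simply connected nilpotent or solvable Lie groups are bi-Lipschitz homeomorphic. The diffeomorphism in Theorem \ref{thm:covers} cannot in general be equivariant when the quasi-isometry is, by the exotic examples of Farrell--Jones \cite{FJ}.
\end{remark}

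In \cite{Xi,Lu}, dimension four is excluded because the method fails there. In our generality the conclusion itself fails.

\begin{thm}\label{thm:four}
There is a uniformly contractible Gromov hyperbolic Riemannian $4$-manifold $X$ of bounded geometry with a quasi-isometry $f:X\to X$ that is at bounded distance from a homeomorphism, but not from any locally quasi-conformal homeomorphism. The boundary $\partial_\infty X$ is a closed Riemannian $3$-manifold, and $f$ acts on it by an isometry.
\end{thm}

The main topological input for Theorem \ref{thm:main} is the bounded rigidity theorem of Chang--Ferry--Yu \cite{CFY} and Guentner--Tessera--Yu \cite{GTY}. It places a homeomorphism near $f$, but gives no control on its modulus of continuity. Our contribution is to deduce from it an extension theorem for embeddings whose constant depends neither on the size of the domain nor on the modulus of continuity (Proposition \ref{prop:uniform}). This lets us run the coloring argument of Tukia and V\"ais\"al\"a on very large tiles, with no boundary map to start from.

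Section \ref{sec:defs} collects definitions and the results from topology that we use. In Section \ref{sec:proof} we prove Theorems \ref{thm:main} and \ref{thm:covers}. Section \ref{sec:discussion} contains examples, the proofs of Corollary \ref{cor:hyp} and Theorem \ref{thm:four}, a comparison with earlier work, and open problems.

\section{Large Scale Geometry of Manifolds}\label{sec:defs}

\subsection{Basics}
We write $B(x,r)$ for an open ball, and $d(g,g')$ for the supremum of the distance between two maps on their common domain. For a subset $A$ of a metric space $X$, set
\[
A^{+r}=\{x: d(x,A)<r\},\qquad A^{-r}=\{x: d(x,X\setminus A)>r\}.
\]
These sets are open, and
\begin{equation}\label{eq:nbhd}
(A\cap A')^{-r}=A^{-r}\cap A'^{-r},\quad (A^{+r})^{-s}\supset A^{+(r-s)},\quad (A^{-r})^{-s}\supset A^{-(r+s)}.
\end{equation}
An \textit{embedding} will mean an injective continuous map from an open subset of an $n$-manifold to an $n$-manifold. By invariance of domain, it is a homeomorphism onto an open set.

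\begin{defi}
A metric space is \textit{uniformly contractible} if for each $r$ there is an $r'$ such that every ball $B(x,r)$ is contractible in $B(x,r')$.
\end{defi}

\begin{defi}
A family of sets is \textit{$r$-separated} if distinct members are more than $r$ apart. A metric space has \textit{asymptotic dimension at most $m$} if, for each $r$, it is covered by the members of $m+1$ families, each $r$-separated and consisting of sets of uniformly bounded diameter.
\end{defi}

Asymptotic dimension is a quasi-isometry invariant; see \cite{BD} for a survey. Uniform contractibility is used through the following standard lemma.

\begin{lemma}\label{lem:extend}
Let $Y$ be uniformly contractible, $Z$ a finite-dimensional regular cell complex, and $u:Z\to Y$ a function sending closed cells to sets of uniformly bounded diameter. A continuous map from a subcomplex of $Z$ to $Y$ at bounded distance from $u$ extends to a continuous map on $Z$ at bounded distance from $u$.
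\end{lemma}
\begin{proof}
Use $u$ on the remaining vertices and proceed by induction over skeleta. The boundary of each cell is sent into a ball of bounded radius, so the cell can be sent into a larger ball of bounded radius.
\end{proof}

\subsection{Bounded Geometry}
\begin{defi}
A \textit{triangulated manifold of bounded geometry} is a connected combinatorial manifold without boundary in which the number of simplices at a vertex is bounded. It carries the path metric for which each simplex is regular Euclidean with unit edges. A \textit{manifold of bounded geometry} is a metric space bi-Lipschitz equivalent to such a complex.
\end{defi}

A complete connected Riemannian manifold with bounded sectional curvature and positive injectivity radius has bounded geometry in this sense \cite{At1,Bo}. For the universal cover of a closed manifold, one simply lifts a smooth triangulation.

Let $Y$ be a triangulated $n$-manifold of bounded geometry. Its simplices have diameter at most $1$, and the number of simplices meeting a ball is bounded in terms of the radius. In particular, for each $r$ the vertices can be colored with finitely many colors so that vertices of the same color are more than $r$ apart.

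Only finitely many vertex stars occur, so small balls have uniformly bi-Lipschitz Euclidean charts. Hence there are $r_0\in(0,1)$ and $\kappa\ge1$ such that for $y\in Y$ and $s\le r_0$:
\begin{enumerate}
\item[(L1)] $B(y,s)$ is contractible in $B(y,\kappa s)$;
\item[(L2)] for $t\ge1$, a subset of $B(y,s)$ with mutual distances at least $s/t$ has at most $\kappa t^n$ points.
\end{enumerate}

\subsection{Three Results from Topology}
Manifolds in this subsection have no boundary. The \textit{tracks} of a homotopy $H$ are the paths $t\mapsto H(x,t)$.

\begin{thm}[Bounded rigidity \cite{CFY,GTY}]\label{thm:gty}
Let $Y$ be a manifold of dimension $n\ge5$ with a proper metric inducing its topology. Suppose that $Y$ is uniformly contractible and has finite asymptotic dimension, and that for each $r$ its balls of radius $r$ are covered by a bounded number of unit balls.

Let $X$ be an $n$-manifold and $\phi:X\to Y$ a proper continuous map. Suppose there are a continuous map $\psi:Y\to X$ and homotopies $H:\phi\psi\simeq\id$ and $H':\psi\phi\simeq\id$ such that the tracks of $H$ and $\phi H'$ have uniformly bounded diameter. Then $\phi$ is at bounded distance from a homeomorphism.
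\end{thm}

This is the Bounded Rigidity Theorem of \cite{GTY}, with distances in $X$ measured after applying $\phi$. It is proved there for spaces of finite decomposition complexity, which include those of finite asymptotic dimension.

\begin{thm}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}; Sullivan \cite{Su}]\label{thm:ek}
Let $M$ be a manifold with a metric. Let $T\subset W$ and $S\subset O$ be subsets, with $T$ compact, $S$ closed, and $W,O$ open. For each $\eta>0$ there is a $\delta>0$ with the following property. If $e:W\to M$ is an embedding with $d(e,\id)\le\delta$ and $e=\id$ on $O\cap W$, then there is a homeomorphism $k$ of $M$, compactly supported in $e(W)$, with
\[
d(k,\id)\le\eta,\qquad k e=\id\ \text{ on }T\cup(S\cap W).
\]
If $M$ is smooth and $e$ is locally quasi-conformal, then $k$ can be taken locally quasi-conformal.
\end{thm}

Theorem \ref{thm:ek} holds in every dimension. Its last sentence is due to Sullivan, with details in \cite[Section 3]{TV1}. We need that sentence only for Theorem \ref{thm:four}.

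Let CAT stand for PL or smooth. Suppose two CAT structures $\Sigma_0,\Sigma_1$ on a manifold $M$ agree near a closed set $C$. A \textit{concordance rel $C$} between them is a CAT structure on $M\times[0,1]$ that restricts to $\Sigma_i$ on $M\times\{i\}$ and is the product structure near $C\times[0,1]$. Concordance rel $C$ is an equivalence relation.

\begin{thm}[Kirby--Siebenmann \cite{KS}]\label{thm:ks}
Let $M$ be a manifold of dimension at least five.
\begin{enumerate}
\item If $M$ is contractible, any two CAT structures on $M$ are concordant.
\item Suppose $M$ is triangulated and $C$ is a subcomplex containing all but finitely many simplices. The CAT structures that agree with a given one near $C$ fall into finitely many concordance classes rel $C$.
\item Suppose $\Sigma_1$ is concordant to $\Sigma_0$ rel $C$. Let $D$ be a closed set and $O$ an open neighborhood of $D$. Then there is an isotopy from $\id$ to a homeomorphism $k$, fixed near $C$ and outside $O$, such that $k^*\Sigma_1$ agrees with $\Sigma_0$ near $C\cup D$ and is concordant to $\Sigma_0$ rel $C\cup D$.
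\end{enumerate}
\end{thm}

Parts (1) and (2) follow from the classification of structures by maps to TOP/CAT \cite[Essay IV, Theorem 10.1]{KS}, a connected space with finite homotopy groups \cite[Essay V, Section 5]{KS}. Part (3) is the local form of ``concordance implies isotopy'' \cite[Essay I, Theorem 4.1]{KS}.

\section{Extension and Approximation}\label{sec:proof}

\subsection{Motivating Example: Euclidean Space}
We outline the argument first for a quasi-isometry $f$ of $\R^n$. Here a dilation turns bounded errors into small ones. After rescaling, $f$ is close to a homeomorphism by the theorem of Chapman--Ferry \cite{CF}, and any two homeomorphisms near $f$ can be glued by Theorem \ref{thm:ek}.

To gain uniformity, tile $\R^n$ by large cubes, colored with $2^n$ colors, and define the homeomorphism one color at a time. If $f$ has been discretized, only finitely many extension problems arise for each color. Solving equal problems in the same way yields a map built from finitely many pieces.

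Three things are needed in general. There are no dilations, so we stretch the metric by hand, and only where the map has already been defined. This is a variant of the open cone construction of controlled topology \cite{FP}. Next, each extension must erode the previous domain by an amount independent of the size of the tiles. Finally, the number of colors must not grow with the size of the tiles. This is what finite asymptotic dimension provides.

For the rest of Section \ref{sec:proof}, $X$ and $Y$ are uniformly contractible triangulated manifolds of bounded geometry, of dimension $n\ge5$ and finite asymptotic dimension. Both are contractible. We fix a quasi-isometry $f:X\to Y$. After a bounded change, we may assume that $f$ is constant on each open simplex and takes values in the vertices of $Y$.

For $D\ge0$, fix a constant $c(D)$ such that a map within $D$ of $f$ never identifies points more than $c(D)$ apart.

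\subsection{Uniform Deformation}
We first remove the compactness assumption from Theorem \ref{thm:ek}.

\begin{lemma}\label{lem:deform}
There is an $\epsilon_0>0$, depending only on $Y$, with the following property. If $U\subset Y$ is open and $e:U\to Y$ is an embedding with $d(e,\id)\le\epsilon_0$, then there is a homeomorphism $k$ of $Y$ with $d(k,\id)\le1$ and $ke=\id$ on $U^{-6}$.
\end{lemma}
\begin{proof}
Color the vertices with colors $1,\dots,N$ so that vertices of the same color are more than $20$ apart. Let $V_i$ be the set of vertices $v$ of color at most $i$ with $B(v,5)\subset U$, and put $t_i=3-i/N$. We construct embeddings $e_i:U\to Y$, starting from $e_0=e$, such that $e_i=\id$ on $V_i^{+t_i}$ and $d(e_i,\id)\le\delta_i$. The numbers $\delta_i\le1$ are chosen below.

For $v\in V_{i+1}\setminus V_i$, apply Theorem \ref{thm:ek} to $e_i$, in the manifold $B(v,6)$, with
\[
W=B(v,4),\qquad T=\overline{B(v,3)},\qquad O=V_i^{+t_i},\qquad S=\overline{V_i^{+t_{i+1}}}.
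\]
These data depend only on the simplices meeting $B(v,20)$ and on which of their vertices lie in $V_i$. There are finitely many possibilities. So, given $\eta_i>0$, a single $\delta_i$ works for all $v$ and all $U$.

We obtain homeomorphisms supported in the disjoint sets $e_i(W)\subset B(v,5)$. Let $k_i$ be their product and put $e_{i+1}=k_ie_i$. This map is the identity on each $T$ and on each $S\cap W$. Off the sets $W$ it equals $e_i$, because $e_i$ is injective. Hence $e_{i+1}=\id$ on $V_{i+1}^{+t_{i+1}}$.

Choose the constants backwards, with $\delta_N=1$, $\eta_i=\delta_{i+1}/2$ and $\delta_i\le\delta_{i+1}/2$. Put $\epsilon_0=\delta_0$ and $k=k_{N-1}\cdots k_0$. Then $d(k,\id)\le\sum\eta_i\le1$. Every point of $U^{-6}$ is within $1$ of $V_N$, so $ke=\id$ there.
\end{proof}

\subsection{Stretching the Metric}
Let $\lambda:Y\to[1,\infty)$ be $1$-Lipschitz. Denote by $d_\lambda$ the path metric with length element $\lambda\,ds$, and by $B_\lambda$ its balls. Integrating along a geodesic gives
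\begin{equation}\label{eq:compare}
d(y,y')\le d_\lambda(y,y')\le d(y,y')\bigl(\lambda(y)+d(y,y')\bigr).
\end{equation}
A path from $y$ of $d_\lambda$-length $r$ has ordinary length at most $r$, so $\lambda\ge\lambda(y)-r$ along it. It follows that
\begin{equation}\label{eq:small}
d_\lambda(y,y')\le r\ \text{ and }\ \lambda(y)\ge2r\quad\Longrightarrow\quad d(y,y')\le 2r/\lambda(y).
\end{equation}

\begin{lemma}\label{lem:stretch}
The space $(Y,d_\lambda)$ satisfies the hypotheses of Theorem \ref{thm:gty}.
\end{lemma}
\begin{proof}
By \eqref{eq:compare}, $d_\lambda$ is proper and induces the original topology. Fix $r\ge1$. Call $y$ \textit{high} if $\lambda(y)\ge100\kappa r/r_0$, and \textit{low} otherwise.

Let $y$ be high. By \eqref{eq:small}, $B_\lambda(y,4r)\subset B(y,9r/\lambda(y))$. By \eqref{eq:compare}, $d_\lambda\le2\lambda(y)d$ on the ball $B(y,9\kappa r/\lambda(y))$. So (L1) shows that $B_\lambda(y,r)$ is contractible in $B_\lambda(y,18\kappa r)$. Also, (L2) shows that for $0<s\le r$,
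\begin{equation}\label{eq:count}
\begin{gathered}
\text{a subset of $B_\lambda(y,4r)$ with mutual $d_\lambda$-distances at least $s$}\\
\text{has at most $\kappa(18r/s)^n$ points.}
\end{gathered}
\end{equation}
Taking $s=1$ bounds the number of unit balls needed to cover $B_\lambda(y,r)$.

Let $y$ be low. Then $B_\lambda(y,r)\subset B(y,r)$. On $B(y,r')$ the two metrics are bi-Lipschitz equivalent, with a constant depending only on $r$ and $r'$. The contractibility and covering bounds at $y$ therefore follow from those for $(Y,d)$.

It remains to bound the asymptotic dimension. Let $m$ be that of $(Y,d)$. Take $m+1$ families for $(Y,d)$ at scale $r$, and intersect their members with the set of low points. By \eqref{eq:compare}, these families are $r$-separated and uniformly bounded for $d_\lambda$.

Now choose a maximal set of high points with mutual $d_\lambda$-distances at least $r$. The $d_\lambda$-balls of radius $r$ about these points cover the high points. By \eqref{eq:count} with $s=r$, the centers can be colored with at most $\kappa18^n$ colors so that centers of the same color are at least $4r$ apart. Each color gives an $r$-separated family of balls. The total number of families is independent of $r$.
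\end{proof}

\subsection{Extension of Embeddings}
\begin{defi}
Let $A\subset X$ be open. An embedding $g:A\to Y$ is \textit{$E$-extendable} if there is a homeomorphism $h:X\to Y$ with $d(h,f)\le E$ and $h=g$ on $A^{-E}$.
\end{defi}

The condition becomes weaker as $E$ increases.

\begin{prop}\label{prop:extend}
Every embedding $g:A\to Y$ at bounded distance from $f$ is $E$-extendable for some $E$.
\end{prop}
\begin{proof}
Step 1 (A homotopy equivalence). The simplices contained in $A$ form a subcomplex that contains $A^{-1}$. By Lemma \ref{lem:extend}, there is a continuous map $\phi:X\to Y$ at bounded distance from $f$ that equals $g$ on $A^{-1}$. It is a quasi-isometry, hence proper.

The same lemma gives a continuous quasi-inverse $\psi_0$ of $\phi$, and a homotopy from $\phi\psi_0$ to $\id$ with bounded tracks. This homotopy is proper, so $\phi\psi_0$ has degree one. Therefore $\phi$ is onto.

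Let $c$ bound the diameters of the fibers of $\phi$. Put $A'=A^{-(c+1)}$ and $\Omega=\phi(A')$. A fiber meeting $A'$ lies in $A^{-1}$, where $\phi$ is injective. Thus $\phi^{-1}(\Omega)=A'$, and $\phi:A'\to\Omega$ is a homeomorphism of open sets. If $\Omega=Y$ we may take $h=\phi$, so assume $\Omega\ne Y$. Since the quasi-isometry $\phi$ maps $X\setminus A'$ onto $Y\setminus\Omega$,
\begin{equation}\label{eq:deep}
\text{for each $s$ there is an $E$ with }\ \phi(A^{-E})\subset\Omega^{-s}.
\end{equation}

Use Lemma \ref{lem:extend} again to choose a continuous quasi-inverse $\psi$ of $\phi$ that equals $\phi^{-1}$ on the simplices contained in $\Omega$. Then $\phi\psi=\id$ on $\Omega^{-1}$, and $\psi\phi=\id$ on $\phi^{-1}(\Omega^{-1})$. Applying the lemma to $Y\times[0,1]$ and $X\times[0,1]$ gives homotopies
\[
H:\phi\psi\simeq\id,\qquad H':\psi\phi\simeq\id
\]
with bounded tracks, stationary on the simplices contained in those two sets. Since $\phi$ sends simplices to sets of bounded diameter, there is an $s_0$ such that $H$ is stationary on $\Omega^{-s_0}$ and $H'$ is stationary on $\phi^{-1}(\Omega^{-s_0})$.

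Step 2 (Stretching). Put $\lambda(y)=1+d(y,Y\setminus\Omega)$. A non-constant track of $H$ or $\phi H'$ has bounded $d$-diameter and contains a point where $\lambda\le1+s_0$. By \eqref{eq:compare}, it has bounded $d_\lambda$-diameter. Lemma \ref{lem:stretch} and Theorem \ref{thm:gty} now give a homeomorphism $h_0:X\to Y$ and a constant $b$ with
\[
d(h_0,\phi)\le d_\lambda(h_0,\phi)\le b.
\]

Step 3 (Correction). Choose $s\ge\max\{2b,2b/\epsilon_0\}$. By \eqref{eq:small}, the embedding $e=h_0\phi^{-1}$ moves each point of $\Omega^{-s}$ by at most $\epsilon_0$. Lemma \ref{lem:deform} gives a homeomorphism $k$ with $d(k,\id)\le1$ and $ke=\id$ on $\Omega^{-(s+6)}$. The homeomorphism $h=kh_0$ is at bounded distance from $f$, and equals $\phi$ on $\phi^{-1}(\Omega^{-(s+6)})$. By \eqref{eq:deep}, $h=g$ on $A^{-E}$ for large $E$.
\end{proof}

For a single bounded set $A$, Proposition \ref{prop:extend} says nothing about $g$, since $A^{-E}$ may be empty. Its strength is that it applies to infinitely many bounded sets at once.

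\begin{prop}[Extension Theorem]\label{prop:uniform}
For each $D$ there is an $E(D)\ge D$ such that every embedding $g:A\to Y$, with $A$ bounded and $d(g,f)\le D$, is $E(D)$-extendable.
\end{prop}
\begin{proof}
Fix $o\in X$. All embeddings in this proof have bounded domain and are within $D$ of $f$, unless stated otherwise. We claim there is an integer $j\ge1$ such that every embedding whose domain misses $B(o,j)$ is $j$-extendable.

If not, choose for each $j$ a counterexample $g_j:A_j\to Y$. After passing to a subsequence, the sets $A_j$ are more than $c(D)$ apart. The maps $g_j$ then combine to one embedding of $\bigcup A_j$, within $D$ of $f$. By Proposition \ref{prop:extend} it is $E$-extendable for some $E$. So is each $g_j$, which is a contradiction once $j\ge E$.

Fix $j$ as in the claim and put $E=\max\{7j,D\}$. Given $g:A\to Y$, apply the claim to its restriction to $A\setminus\overline{B(o,j)}$. We obtain a homeomorphism $h$ within $j$ of $f$ such that $h=g$ at all points $x\in A^{-j}$ with $d(x,o)>2j$. If every point of $A^{-E}$ has $d(x,o)>2j$, we are done.

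Otherwise $B(o,4j)\subset A^{-j}$. Define $h'$ to be $g$ on $B(o,4j)$ and $h$ on $\{x:d(x,o)>2j\}$. The two definitions agree on the overlap. Thus $h'$ is a local homeomorphism, and it is proper because $d(h',f)\le E$. It is therefore a covering map. Since $X$ is connected and $Y$ is simply connected, $h'$ is a homeomorphism. It equals $g$ on $A^{-j}$.
\end{proof}

\subsection{Maps of Finite Type}\label{sec:type}
We next make precise what it means for two extension problems to be the same.

Fix a large number $\rho$. Label the vertices of $X$ and $Y$ with finitely many labels, so that distinct vertices of the same complex within distance $\rho$ have distinct labels. Let $\Delta$ be the simplex spanned by the labels. The labeling defines simplicial maps $X\to\Delta$ and $Y\to\Delta$, both denoted $\pi$, which embed each subcomplex of diameter at most $\rho$.

The subcomplexes $K$ and $J$ used below have diameters bounded by constants that do not depend on the labeling. We take $\rho$ larger than all of these constants.

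\begin{defi}
Let $F:A\to Y$ be a map on a subset of $X$. Its \textit{picture} on a set $T\subset X$ is
\[
F[T]=\{(\pi x,\pi Fx):x\in T\cap A\}\subset\Delta\times\Delta.
\]
The map $F$ has \textit{finite type} if only finitely many sets occur as $F[\sigma]$, where $\sigma$ ranges over the closed simplices of $X$.
\end{defi}

Our normalized map $f$ has finite type. If $F$ has finite type, then only finitely many sets occur as pictures of $F$ on subcomplexes, since these are unions of pictures on simplices.

\begin{defi}
Let $V$ be a set of vertices of $X$, and let $r>d(F,f)$. For a finite set of vertices $P$, let $K$ be the union of the closed simplices meeting $P^{+r}$. Let $J$ be the union of the closed simplices of $Y$ meeting $f(K)^{+r}$. The \textit{patch} of $(F,V)$ around $P$, of radius $r$, is the list
\[
\bigl(\pi K,\ \pi J,\ \pi P,\ \pi(V\cap K),\ f[K],\ F[K]\bigr).
\]
\end{defi}

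\begin{lemma}\label{lem:patch}
If $F:A\to Y$ has finite type, only finitely many patches occur. Suppose $P$ and $P'$ have the same patch, and that the associated complexes $K,J$ and $K',J'$ have diameter at most $\rho$. Then there are label-preserving simplicial isomorphisms $\alpha:K\to K'$ and $\beta:J\to J'$ such that
\begin{enumerate}
\item $\alpha$ carries $P$, $V\cap K$, $A\cap K$ to $P'$, $V\cap K'$, $A\cap K'$ respectively;
\item $\beta f=f\alpha$ on $K$, and $\beta F=F\alpha$ on $A\cap K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each entry of the list takes finitely many values. Put $\alpha=(\pi|_{K'})^{-1}\pi$ and $\beta=(\pi|_{J'})^{-1}\pi$. If $x\in A\cap K$, then $(\pi x,\pi Fx)\in F[K']$. So $\alpha x\in A$ and $\pi F\alpha x=\pi Fx$. Since $Fx\in J$ and $F\alpha x\in J'$, this says $F\alpha x=\beta Fx$. The other assertions follow in the same way.
\end{proof}

\begin{prop}\label{prop:finite}
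The map $f$ is at bounded distance from a homeomorphism of finite type.
\end{prop}
\begin{proof}
Step 1 (Constants and tiles). Let $m$ be the asymptotic dimension of $X$. Using Proposition \ref{prop:uniform}, define $D_0=0$ and $D_{i+1}=E(D_i)$, and set
\[
R=2+c(D_{m+1})+D_1+\dots+D_{m+1},\qquad R_i=R-(D_1+\dots+D_i).
\]
Only now do we choose the tiles. Cover the vertex set of $X$ by the members of $10R$-separated families $\mathcal P_0,\dots,\mathcal P_m$, consisting of vertex sets of uniformly bounded diameter. Let $V_i$ be the union of all members of $\mathcal P_0,\dots,\mathcal P_{i-1}$.

We construct embeddings $F_i:V_i^{+R_i}\to Y$ of finite type with $d(F_i,f)\le D_i$. The map $F_0$ has empty domain. Suppose $F_i$ has been constructed.

Step 2 (Local solutions). A \textit{solution} for $P\in\mathcal P_i$ is an embedding $h_P:P^{+3R}\to Y$ such that
\[
d(h_P,f)\le D_{i+1},\qquad h_P=F_i\ \text{ on }P^{+3R}\cap V_i^{+R_{i+1}}.
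\]
Solutions exist. Indeed, apply Proposition \ref{prop:uniform} to the restriction of $F_i$ to $P^{+4R}\cap V_i^{+R_i}$, and use \eqref{eq:nbhd}.

Suppose $P,P'\in\mathcal P_i$ have the same patch of $(F_i,V_i)$ of radius $4R$. The maps $\alpha,\beta$ of Lemma \ref{lem:patch} preserve lengths of paths, and all distances in the definition of a solution are realized by paths in $K$ or $J$. So $\beta h_P\alpha^{-1}$ is a solution for $P'$ whenever $h_P$ is one for $P$. Choose one solution for each of the finitely many patches, and transport it in this way to all tiles with that patch.

Step 3 (Assembly). Define
\[
F_{i+1}=F_i\ \text{ on }V_i^{+R_{i+1}},\qquad F_{i+1}=h_P\ \text{ on }P^{+R_{i+1}}\quad(P\in\mathcal P_i).
\]
These open sets cover $V_{i+1}^{+R_{i+1}}$, and the definitions agree on overlaps. So $F_{i+1}$ is continuous and within $D_{i+1}$ of $f$.

Suppose $F_{i+1}(x)=F_{i+1}(x')$. Then $d(x,x')<R$. If neither point lies in a set $P^{+R_{i+1}}$, then $x=x'$ because $F_i$ is injective. Otherwise both lie in some $P^{+2R}$. There $F_{i+1}$ agrees with $h_P$ wherever it is defined, so again $x=x'$.

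For a simplex $\sigma$, the picture $F_{i+1}[\sigma]$ is the union of $F_i[\sigma\cap V_i^{+R_{i+1}}]$ and at most one set $h_P[\sigma\cap P^{+R_{i+1}}]$. The first is determined by the patch around the vertex set of $\sigma$. The second is determined by $\pi\sigma$ and the patch around $P$. Hence $F_{i+1}$ has finite type.

Step 4 (Conclusion). Since $R_{m+1}\ge2$, the embedding $F_{m+1}$ is defined on all of $X$. It is proper, so its image is closed as well as open. Thus it is onto.
\end{proof}

\subsection{Straightening}
The homeomorphism just constructed consists of finitely many pieces, but these may be wild. We now make them piecewise linear or smooth. The obstructions vanish globally because $X$ is contractible. The point is to realize this with finitely many local moves.

We treat two cases together. In the \textit{PL case}, $\Sigma_X$ and $\Sigma_Y$ are the PL structures of the triangulations. In the \textit{smooth case}, $X$ and $Y$ are universal covers of closed smooth manifolds with lifted smooth triangulations, and $\Sigma_X,\Sigma_Y$ are the smooth structures. In the smooth case we choose the labeling so that the label of a vertex determines its image in the closed manifold. The maps $\alpha,\beta$ of Lemma \ref{lem:patch} then commute with the covering projections. In both cases, therefore, they preserve $\Sigma_X$ and $\Sigma_Y$ on open sets.

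\begin{prop}\label{prop:straight}
The map $f$ is at bounded distance from a CAT isomorphism of finite type.
\end{prop}
\begin{proof}
Color the vertices of $X$ with colors $1,\dots,N$ so that vertices of the same color are more than $20$ apart. Let $C_i$ be the union of the closed stars $\St(v)$ of the vertices of color at most $i$. Let $W_v$ be the union of the open stars of the vertices of $\St(v)$. This is an open neighborhood of $\St(v)$ of diameter at most $4$, and its complement is a subcomplex.

We construct homeomorphisms $G_i:X\to Y$ of finite type, at bounded distance from $f$, with the following property:
\begin{equation}\label{eq:conc}
\Sigma_i=G_i^*\Sigma_Y\ \text{ agrees with $\Sigma_X$ near $C_i$ and is concordant to it rel $C_i$.}
\end{equation}
Take $G_0$ from Proposition \ref{prop:finite}. Since $C_0$ is empty, \eqref{eq:conc} holds by Theorem \ref{thm:ks}(1).

Suppose $G_i$ is given, and let $v$ have color $i+1$. A \textit{move at $v$} is a homeomorphism $k_v$ of $X$, compactly supported in $W_v$ and equal to the identity near $C_i$, such that $k_v^*\Sigma_i$ agrees with $\Sigma_X$ near $\St(v)$. Two moves are \textit{equivalent} if the resulting structures are concordant rel
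\[
C_i\cup\St(v)\cup(X\setminus W_v).
\]
By Theorem \ref{thm:ks}(2), there are finitely many equivalence classes of moves at $v$.

These notions involve only the sets $\St(v)$ and $C_i\cap W_v$ and the structures $\Sigma_X,\Sigma_i$ on $W_v$. Let $V$ be the set of vertices of color at most $i$, and consider the patch of $(G_i,V)$ around $\{v\}$, with a fixed radius larger than $10$ and than $d(G_i,f)$. If $v$ and $v'$ have the same patch, then conjugation by $\alpha$ carries moves at $v$ to moves at $v'$ and preserves equivalence. For each patch, choose one move from each class, and transport these moves to all vertices with that patch. Call them \textit{standard}.

Apply Theorem \ref{thm:ks}(3) with $C=C_i$ and with $D$ the union of the stars of color $i+1$. For $O$ take a union of neighborhoods of these stars, each with compact closure in the corresponding $W_v$. The resulting homeomorphism $k$ is a product of moves $k_v$, and $k^*\Sigma_i$ is concordant to $\Sigma_X$ rel $C_{i+1}$.

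Replace each $k_v$ by the equivalent standard move, and call the new product $k'$. The concordances given by these equivalences are products outside the disjoint sets $W_v$. They combine to a concordance rel $C_{i+1}$ between $k^*\Sigma_i$ and $k'^*\Sigma_i$. Thus $G_{i+1}=G_ik'$ satisfies \eqref{eq:conc}.

Since $d(k',\id)\le4$, the distance from $f$ grows by an amount depending only on the quasi-isometry constants. On a simplex $\sigma$ meeting $W_v$, the picture of $G_{i+1}$ is determined by $\pi\sigma$, the patch, and the standard move. On all other simplices it is unchanged. So $G_{i+1}$ has finite type.

Finally $C_N=X$, so $G_N$ is a CAT isomorphism.
\end{proof}

\subsection{Main Theorem}
A subdivision of a triangulated manifold is \textit{bounded} if each simplex is cut into a bounded number of simplices, of finitely many isometry types in all.

\begin{thm}[Main Theorem]\label{thm:mainmain}
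Let $X$ and $Y$ be uniformly contractible triangulated manifolds of bounded geometry and dimension $n\ge5$, and suppose $X$ has finite asymptotic dimension. Then every quasi-isometry $f:X\to Y$ is at bounded distance from a simplicial isomorphism between bounded subdivisions of $X$ and $Y$. Such an isomorphism is bi-Lipschitz.
\end{thm}
\begin{proof}
The space $Y$ also has finite asymptotic dimension, being quasi-isometric to $X$. Let $F$ be given by the PL case of Proposition \ref{prop:straight}. The pictures $F[\sigma]$ are finitely many compact polyhedra in $\Delta\times\Delta$. Choose a linear triangulation of $\Delta\times\Delta$, refining the product cell structure, in which they are all subcomplexes.

Pull this triangulation back to each simplex $\sigma$ by the homeomorphism $x\mapsto(\pi x,\pi Fx)$ from $\sigma$ to $F[\sigma]$. The results agree on common faces and give a bounded subdivision of $X$. The map $F$ sends each new simplex affinely into a simplex of $Y$, and the images form a subdivision of $Y$. It is bounded, because only finitely many affine maps occur up to isometry and each simplex of $Y$ meets the images of boundedly many simplices of $X$.

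The maps $F$ and $F^{-1}$ are uniformly Lipschitz on the simplices of these subdivisions. Since $X$ and $Y$ carry path metrics, $F$ is bi-Lipschitz.
\end{proof}

Theorem \ref{thm:main} follows at once.

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Lift smooth triangulations of $M$ and $M'$. The universal covers are uniformly contractible, and are quasi-isometric to the fundamental groups. The smooth case of Proposition \ref{prop:straight} gives a diffeomorphism $F$ of finite type at bounded distance from the given quasi-isometry.

Labels determine images in $M$ and $M'$. So, up to deck transformations of source and target, $F$ has only finitely many restrictions to closed vertex stars. By compactness of the stars, $DF$ and its inverse are bounded. Hence $F$ is bi-Lipschitz.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Examples}
\begin{proof}[Proof of Corollary \ref{cor:hyp}]
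A geodesic Gromov hyperbolic space of bounded geometry is roughly similar to a convex subset of some real hyperbolic space \cite[Theorem 1.1]{BS}. It therefore has finite asymptotic dimension, and Theorem \ref{thm:main} gives the first assertion.

A contractible manifold of dimension at least two has one end, so $\partial_\infty X$ is connected. Every quasi-symmetry $\partial_\infty X\to\partial_\infty Y$ is thus a power quasi-symmetry \cite[Chapter 11]{He}. If $X$ and $Y$ are visual, it is induced by a quasi-isometry \cite[Sections 7 and 8]{BS}. A bounded change does not affect boundary values.
\end{proof}

\begin{example}
Hadamard manifolds of pinched negative curvature are uniformly contractible, hyperbolic and visual, and have bounded geometry. The same is true of the metric similarity spaces of \cite{Lu}. In dimensions at least five, Corollary \ref{cor:hyp} thus contains the bi-Lipschitz approximation statements of \cite{Xi} and \cite{Lu}, with no group action and no fixed boundary point.
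\end{example}

\begin{example}
Let $G$ be a connected Lie group with maximal compact subgroup $K$. With an invariant Riemannian metric, $G/K$ is contractible and homogeneous, and it has finite asymptotic dimension \cite{CG}. So among such spaces of dimension at least five, the quasi-isometric and bi-Lipschitz classifications coincide.
\end{example}

\begin{example}
Theorem \ref{thm:covers} applies when $\pi_1M$ is hyperbolic or virtually polycyclic, is a lattice in a connected Lie group, or is a subgroup of a finitely generated Coxeter group; see \cite{BD}.
\end{example}

\subsection{Dimension Four}
We use two facts about smooth $4$-manifolds.

\begin{thm}[Donaldson--Sullivan \cite{DS}]\label{thm:ds}
There are closed simply connected smooth $4$-manifolds $M,M'$ that are homeomorphic but not quasi-conformally homeomorphic.
\end{thm}

\begin{thm}[\cite{Wa,CFHS,Ma}; see also \cite{Ki}]\label{thm:cork}
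Let $M,M'$ be homeomorphic closed simply connected smooth $4$-manifolds. There are a compact contractible smooth $4$-manifold $Q\subset M$ and a smooth involution $\tau$ of $\partial Q$ such that $M'$ is diffeomorphic to $Q\cup_\tau(M\setminus\operatorname{int}Q)$.
\end{thm}

The pair $(Q,\tau)$ is called a cork. The first example is due to Akbulut \cite{Ak}.

\begin{proof}[Proof of Theorem \ref{thm:four}]
Take $M,M'$ from Theorem \ref{thm:ds} and $(Q,\tau)$ from Theorem \ref{thm:cork}. Give $Z=\partial Q$ a $\tau$-invariant Riemannian metric $g_Z$. Let
\[
X=Q\cup\bigl(Z\times[0,\infty)\bigr),\qquad Q_t=Q\cup\bigl(Z\times[0,t]\bigr),
\]
and give $X$ a Riemannian metric equal to $dt^2+e^{2t}g_Z$ for $t\ge1$.

Step 1 (Geometry of $X$). As $t\to\infty$, balls of fixed radius converge smoothly to balls in $\Hyp^4_\R$, so $X$ has bounded geometry. Fix $r$. An $r$-ball centered at large height lies in the product of a small convex ball of $Z$ and an interval, and this product has diameter bounded in terms of $r$. All other $r$-balls lie in a single compact contractible set $Q_t$. Thus $X$ is uniformly contractible.

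The part of the end lying over a minimizing geodesic of $Z$ is a piece of the hyperbolic plane. This gives
\[
d\bigl((z,t),(z',t')\bigr)=t+t'+2\log\bigl(d_Z(z,z')+\max\{e^{-t},e^{-t'}\}\bigr)+O(1).
\]
So $X$ is roughly isometric to the hyperbolic cone over $Z$ of \cite[Section 7]{BS}. It is Gromov hyperbolic with boundary $(Z,d_Z)$.

Let $T=\tau\times\id$, an isometry of $Z\times(1,\infty)$. Define $f$ to be $T$ on this set and the identity on $Q_1$. Then $f$ is a quasi-isometry with boundary map $\tau$. By Freedman \cite{Fr}, $\tau$ extends to a homeomorphism of $Q_1$, so $f$ is at bounded distance from a homeomorphism.

Step 2 (The obstruction). Suppose $h$ is a locally quasi-conformal homeomorphism of $X$ with $d(h,f)\le D$. For large $s$, consider $T^{-1}h$ on $Z\times(s,4s)$. It changes the height by at most $D$, and moves the $Z$-coordinate by at most $De^{D-s}$. In the coordinates $(z,t/s)$, it is therefore a locally quasi-conformal embedding of $Z\times(1,4)$ into $Z\times(0,\infty)$. It converges uniformly to the inclusion, in the product metric, as $s\to\infty$.

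By Sullivan's part of Theorem \ref{thm:ek}, for large $s$ there is a locally quasi-conformal homeomorphism $k$, compactly supported in $Z\times(1,\infty)$, with $kT^{-1}h=\id$ on $Z\times[2s,3s]$. Extend $TkT^{-1}$ to $X$ by the identity. Then $h'=(TkT^{-1})h$ is a locally quasi-conformal homeomorphism of $X$ that equals $T$ on $Z\times[2s,3s]$.

It follows that $h'$ preserves $Q_{3s}$ and equals $\tau\times\id$ on a collar of its boundary. Identify $Q_{3s}$ with $Q$. Then $h'$ on $Q$, together with the identity on $M\setminus\operatorname{int}Q$, is a quasi-conformal homeomorphism $M\to M'$. This contradicts Theorem \ref{thm:ds}.
\end{proof}

\begin{remark}
The obstruction is unstable. By Theorem \ref{thm:main}, the quasi-isometry $f\times\id$ of $X\times\R$ is at bounded distance from a bi-Lipschitz homeomorphism.
\end{remark}

\subsection{Comparison with Earlier Results}
The proofs in \cite{TV2,Xi,Lu} begin by lifting a boundary map to a homeomorphism, using coordinates of the form (boundary)$\,\times\,$(height). Quasi-symmetry then supplies a compact family of local problems. We owe to \cite{TV2} the idea of coloring tiles and solving finitely many problems for each color. The lift, however, is not available to us. The boundary of a hyperbolic manifold group need not be a sphere \cite{DJ}, and the manifolds of Theorem \ref{thm:main} need not be hyperbolic at all.

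The earlier method keeps two advantages. It applies in dimensions two and three, and it yields constants that depend only on the distortion of the boundary map. We make no such claim about our constants, since we use Theorem \ref{thm:gty} only qualitatively. For pinched Hadamard surfaces, see also Benoist--Hulin \cite{BH}, who show that harmonic quasi-isometries are quasi-conformal diffeomorphisms.

On the topological side, Attie \cite{At1,At2} and Block--Weinberger \cite{BW} developed surgery for manifolds of bounded geometry, with applications to spaces such as the product of a closed manifold and $\R^k$. We do not use that theory. Dranishnikov--Ferry--Weinberger \cite{DFW} constructed a bounded homotopy equivalence between uniformly contractible manifolds that is not at bounded distance from any homeomorphism. So uniform contractibility alone does not suffice in Theorem \ref{thm:main}.

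\subsection{Concluding Remarks}
Finite asymptotic dimension enters our proof twice, in Theorem \ref{thm:gty} and in the choice of tiles. The first use needs only finite decomposition complexity. The second needs a bound on the number of colors before the size of the tiles is chosen.

\begin{prob}
Does Theorem \ref{thm:main} hold for manifolds of finite decomposition complexity?
\end{prob}

We have not treated dimension three, where Theorem \ref{thm:gty} is not available.

\begin{prob}
Does Theorem \ref{thm:main} hold for $n=3$?
\end{prob}

Finally, the obstruction in Theorem \ref{thm:four} sits in a compact part of $X$, and the example gives no information about manifolds with co-compact isometry group.

\begin{prob}
Is every quasi-isometry between universal covers of closed aspherical smooth $4$-manifolds at bounded distance from a bi-Lipschitz homeomorphism?
\end{prob}

\end{document}
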